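# Equivalence of Liberal Program Schemes is Decidable: Terms, Automata, and Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** A program scheme is a flowchart whose function and predicate symbols are left uninterpreted. It is *liberal* if no execution computes the same term twice. Paterson introduced this class in 1967 and left its equivalence problem open. We show that the problem is decidable, with no restriction on control flow, on arities, or on discarded computations. We reduce equivalence, including agreement on divergence, to the zeroness of weighted automata that generate finite sets of terms. We then bound the size of a smallest witness for such an automaton, by showing that a witness of size $n$ is detected by a finite model with $n^{o(1)}$ states.

**Keywords:** program schemes, equivalence problem, weighted automata, polynomial identities

## 1 Introduction

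Many program transformations are valid whatever the basic operations of the program mean. Reordering independent assignments and unrolling a loop are familiar examples. *Program schemes* isolate this kind of reasoning: two schemes are equivalent if they have the same outcome under every interpretation of their symbols. Equivalence is decidable for schemes with one variable [10], but Luckham, Park and Paterson showed that it is undecidable in general [11].

The undecidability proof uses schemes that compute the same terms repeatedly, so that several variables act as heads on one tape. Paterson therefore studied *liberal* schemes, in which this never happens [13]. He decided equivalence for the *progressive* ones, in which each computed value is used by the next assignment. Other subclasses have been treated since [6, 15], but to our knowledge the problem for all liberal schemes has remained open. It contains the equivalence problem for deterministic multitape automata, which Harju and Karhumäki solved in 1991 [9].

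We settle the general case.

**Theorem 1 (Decidability).** *There is an algorithm that decides whether two given liberal schemes are equivalent.*

Two features separate liberal schemes from multitape automata. First, a scheme may start and abandon unboundedly many side computations, and equivalent schemes may interleave them differently. Second, a side computation may matter only because it can diverge.

We handle divergence by choosing the interpretation at random, in a way that gives a suitable infinite execution positive probability. We handle interleaving by evaluating the computed terms in a finite model, whose value does not depend on the order of computation. The main work is to make this model much smaller than the counterexample it detects.

**Roadmap.** Section 2 defines schemes and translates them into *term automata*. Section 3 defines models and establishes the existence of small ones. Section 4 derives the decision procedure. Section 5 discusses related and further work. The longer proofs are in the appendices.

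Logarithms are to base 2, and $[n]=\{1,\dots,n\}$.

## 2 Liberal Schemes: Programs and Terms

### 2.1 Schemes

**Definition 2 (Scheme).** A *scheme* over variables $x_1,\dots,x_k$ is a finite flowchart with a start location. Each location carries one of these instructions:

- a *function assignment* $x:=f(y_1,\dots,y_r)$, with one successor;
- a *copy* $x:=y$, with one successor;
- a *test* $p(y_1,\dots,y_r)$, with a successor for each truth value;
- $\mathsf{halt}(y_1,\dots,y_r)$.

The arity $r$ may be zero. An *interpretation* supplies a domain, total functions and predicates, and initial values for the variables. The *outcome* is the tuple returned by $\mathsf{halt}$, or $\bot$ if the execution is infinite. Schemes are *equivalent* if their outcomes agree under every interpretation.

It suffices to consider *Herbrand* interpretations [11]. Here the values are terms, $x_i$ starts as a special constant $\bar x_i$, and the interpretation assigns a truth value to each *atom* $p(t_1,\dots,t_r)$. Indeed, any interpretation induces such an assignment, which determines the same path and the same output terms. From now on all interpretations are Herbrand.

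**Definition 3 (Liberal and free schemes).** A scheme is *liberal* if no execution has two function-assignment steps producing the same term. It is *free* if no execution tests the same atom twice.

In a free scheme, every finite path from the start is followed under some interpretation, by induction on its length. The atoms tested on an infinite path are therefore distinct, so the same holds for infinite paths.

**Example 4 (Side computations).** The following scheme is liberal and free:

$$\mathsf{while}\ p(x)\ \{\ y:=g(x);\ \ \mathsf{while}\ q(y)\ \{y:=f(y)\};\ \ x:=f(x)\ \};\ \ \mathsf{halt}(x).$$

No value of $y$ reaches the output. Removing the inner loop nevertheless gives an inequivalent scheme, since that loop may diverge.

**Lemma 5 (Freeness [13]).** *From a liberal scheme one can compute an equivalent scheme that is liberal and free.*

*Proof.* Record in the location which variables hold equal terms. Record also the results of all past tests whose arguments are still held by variables. A copy or a test updates this finite information in the evident way. By liberality, a function assignment produces a new term, which equals no other held term and occurs in no past test. The information can thus be maintained exactly. Replace each test whose result is recorded by a jump to the appropriate successor. ∎

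### 2.2 Random interpretations

Make each atom true independently with probability $1/2$. Two schemes *agree almost surely* if their outcomes are equal with probability one. This is weaker than equivalence, as Example 4 shows. To close the gap, we let a finite table override part of the random interpretation.

**Definition 6 (Table).** A *table* $\mathcal T$ consists of a set of labels $\Lambda=\{0,\dots,B\}$, a partial map $\mathcal T_f:\Lambda^r\rightharpoonup\Lambda$ for each $r$-ary function symbol, and a partial map $\mathcal T_p:\Lambda^r\rightharpoonup\{\mathsf{true},\mathsf{false}\}$ for each $r$-ary predicate symbol.

Add fresh unary predicates $\mathsf{seed}_1,\dots,\mathsf{seed}_B$. An interpretation $J$ of the enlarged signature labels terms recursively:

- The label of $t=f(t_1,\dots,t_r)$ is $\mathcal T_f$ applied to the labels of the $t_i$, if this is defined.
- Otherwise, and for input constants, it is the least $\lambda$ such that $\mathsf{seed}_\lambda(t)$ holds, or $0$ if there is none.

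The interpretation $\mathcal T(J)$ gives an atom the value of $\mathcal T_p$ on the labels of its arguments. Where this is undefined, it agrees with $J$.

From a scheme $S$ we obtain a scheme $S^{\mathcal T}$ that behaves under $J$ as $S$ does under $\mathcal T(J)$. It stores the labels of its variables in its location, and tests the seed predicates when it needs them. It performs the same function assignments as $S$, so it is liberal if $S$ is.

**Lemma 7 (Reduction to almost sure agreement).** *Let $S_1,S_2$ be liberal and free, over the same $k$ variables and with at most $s$ locations each. They are equivalent if and only if $S_1^{\mathcal T}$ and $S_2^{\mathcal T}$ agree almost surely for every table with $B=k+3\cdot k!\,2^ks$.*

*Proof.* By choosing a divergent execution to be ultimately periodic, and forcing its period with a table (see Appendix A.1). ∎

### 2.3 Term automata

Let $\Sigma$ be a finite ranked alphabet whose only constant is $o$. A *diagram* is a finite nonempty set of $\Sigma$-terms that is closed under subterms. We call its elements *nodes*.

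**Definition 8 (Term automaton).** A *term automaton* $A$ has finitely many states, each with at most $k$ registers. States have rational final weights, and states with one register also have rational initial weights.

A transition from $q$ to $q'$ has a rational weight. It creates a term $\sigma(u_1,\dots,u_r)$, for a specified $\sigma\ne o$, from the contents $u_i$ of specified registers of $q$. It then fills the registers of $q'$ according to a specified injection into the registers of $q$ together with the new term.

A *run* starts in a state with one register, holding $o$. Its weight is the product of its initial, transition and final weights. Its diagram consists of $o$ and the terms it creates. We require that **no run creates the same term twice**.

We write $[\![A]\!](G)$ for the total weight of the runs with diagram $G$. All these runs have $|G|-1$ transitions, so the sum is finite.

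**Lemma 9 (From schemes to automata).** *From a liberal and free scheme $S$ one can compute a term automaton $A_S$, such that $S_1$ and $S_2$ agree almost surely if and only if $[\![A_{S_1}]\!]=[\![A_{S_2}]\!]$.*

*Proof.* The automaton computes the Fourier coefficients of the events "$S$ returns $\tau$" (see Appendix A.2). ∎

## 3 Models

Fix a term automaton $A$ with $d$ states and at most $k$ registers per state. Put

$$C=\sum_{\sigma\neq o}k^{\mathrm{arity}(\sigma)}.$$

We may assume $C\ge1$. We first equip diagrams with spanning trees, which allow us to address their nodes.

**Definition 10 (Layout).** A *layout* of a diagram gives each node $v\ne o$ an argument position $j_v$ and a *slot* $s_v\in\{0,\dots,C\}$. The argument of $v$ in position $j_v$ is its *parent*. Distinct nodes with the same parent must have different slots.

A *thread* is a maximal sequence of nodes, each after the first being the child in slot $0$ of the previous one. The *level* of a node, or of its thread, is the number of nonzero slots on its path from $o$.

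**Lemma 11 (Shallow layouts).** *The diagram of any run of $A$ has a layout in which all levels are at most $k$.*

*Proof.* By bounding a Strahler number by the number of registers (see Appendix B.1). ∎

**Definition 12 (Model).** A *model* over a field $K\supseteq\mathbb Q$ is a finite set $\Omega$ with weights $W_o(\omega)\in K$ and $W(\sigma,j,s;\omega;\omega_1,\dots,\omega_r)\in K$, where the $\omega$'s range over $\Omega$. The value of a diagram is

$$\mathrm{val}(G)=\sum_{\text{layouts}}\ \sum_{\omega:G\to\Omega}W_o(\omega(o))\prod_{\substack{v=\sigma(u_1,\dots,u_r)\in G\\ v\neq o}}W\big(\sigma,j_v,s_v;\omega(v);\omega(u_1),\dots,\omega(u_r)\big).$$

We put

$$\Phi_n=\sum_{|G|=n}[\![A]\!](G)\,\mathrm{val}(G),\qquad\qquad \Delta(z)=d\,(2^{C+1}z)^k.$$

**Lemma 13 (Transfer).** *For every model there is a weighted multigraph with at most $\Delta(|\Omega|)$ vertices, carrying initial and final weights, in which the paths with $n-1$ edges have total weight $\Phi_n$. Hence if $\Phi_n=0$ for all $n\le\Delta(|\Omega|)$, then $\Phi_n=0$ for all $n$.*

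*Proof.* A vertex is a state of $A$ together with, for each register, an element of $\Omega$ and a set of used slots. An edge is a transition of $A$ together with a choice of $j$, $s$ and $\omega$ for the new node. The slot $s$ must be unused at the chosen parent, and it becomes used. The edge weight is the transition weight times the corresponding $W$.

Initially no slot is used, and initial weights are multiplied by $W_o$. Final weights are those of $A$. A run creates each node once and takes all arguments from registers. So the paths above a given run correspond exactly to the layouts and assignments $\omega$ of its diagram.

The last claim is the Cayley–Hamilton theorem for the adjacency matrix. ∎

A model that detects a diagram of size $n$ is easy to find: let $\Omega$ record the address of each node. But that model is too large for Lemma 13 to help. The next two lemmas let us shrink it.

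For a function $g$ from words of length $L$ to a field, the *cut ranks* of $g$ are the ranks of the matrices

$$\big(g(uv)\big)_{|u|=i,\ |v|=L-i}\qquad(0\le i\le L).$$

We use the same notion for tensors with ordered factors.

**Lemma 14 (Few colours).** *Let $L\le n$ and let $g:[n]^L\to K$ have cut ranks at most $w$. Suppose its support contains the word $12\cdots L$ and is invariant under permutations of the colours $[n]$. Then the support contains a word with at most $1+\lceil\log L\rceil\log w$ distinct colours.*

*Proof.* We maintain a word in the support, and a partition of its positions into intervals that use disjoint sets of colours. We start with $12\cdots L$ and singletons, and merge adjacent intervals in pairs over $\lceil\log L\rceil$ rounds.

Let adjacent intervals $I,I'$ use the colour sets $P,P'$. Choose a largest matching between $P$ and $P'$ such that identifying matched colours leaves the word in the support, and make these identifications. Let $r$ be the smaller of the two numbers of unmatched colours. The merged interval uses $\max(|P|,|P'|)+r$ colours, so it suffices to show $r\le\log w$.

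Pick unmatched colours $a_1,\dots,a_r\in P$ and $b_1,\dots,b_r\in P'$. For $S,T\subseteq[r]$, replace $a_i$ by $b_i$ within $I$ for $i\in S$, and replace $b_i$ by $a_i$ within $I'$ for $i\in T$.

If $S=T$, this permutes the colours, so the result lies in the support. If $S\ne T$, the result is, up to a permutation of colours, the word given by a larger matching. It therefore lies outside the support. The cut between $I$ and $I'$ thus has an invertible diagonal submatrix of size $2^r$. ∎

We identify a function $g$ on words with the noncommutative polynomial $\sum_u g(u)u$. We say that $g$ is *nonzero in dimension $N$* if it does not vanish on $N\times N$ matrices of independent indeterminates. This property persists as $N$ increases.

**Lemma 15 (Small matrices).** *Let $t\geq0$ and let $\rho\ge2^t$ be a power of two. Let $g\neq0$ be a homogeneous noncommutative polynomial of degree less than $2^{2^t}$, with cut ranks at most $2^\rho$. Suppose its coefficients lie in a field of characteristic two, or in a field of rational functions over $\mathbb Q$. Then $g$ is nonzero in dimension*

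$$N(t,\rho)=(2^t\rho)^{2t}.$$

*Proof.* By induction on $t$. A word is divided into short segments, which are evaluated in an algebra whose nonzero elements have scalar leading terms. The same matrix space can then be used again to evaluate the sequence of segments (see Appendix B.2). ∎

**Theorem 16 (Small models).** *From $A$ one can compute $n_0$ with the following property. If $[\![A]\!]$ is nonzero on a diagram of size $n\ge n_0$, then some model satisfies $\Delta(|\Omega|)<n$ and $\Phi_n\ne0$.*

*Proof.* Start with the model that records addresses. Replace the position counter of each thread, from the deepest level upwards, using Lemmas 14 and 15 (see Appendix B.3). ∎

## 4 Decidability

We now combine the two halves of the development.

**Theorem 17 (Equivalence of term automata).** *It is decidable whether two term automata satisfy $[\![A_1]\!]=[\![A_2]\!]$.*

*Proof.* Take their disjoint union and negate the initial weights of $A_2$. This gives $A$ with $[\![A]\!]=[\![A_1]\!]-[\![A_2]\!]$.

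Suppose $[\![A]\!]\ne0$, and let $n$ be the least size of a diagram with nonzero coefficient. Every model has $\Phi_1=\dots=\Phi_{n-1}=0$. By Lemma 13, every model with $\Delta(|\Omega|)<n$ also has $\Phi_n=0$. Theorem 16 then gives $n<n_0$. So it suffices to compute the coefficients of the finitely many diagrams of size less than $n_0$. ∎

*Proof of Theorem 1.* Give both schemes the same variables, and make them free by Lemma 5. For each of the finitely many tables in Lemma 7, form $S_1^{\mathcal T}$ and $S_2^{\mathcal T}$, and make these free too. Translate them by Lemma 9 and compare the automata by Theorem 17. The original schemes are equivalent exactly when all comparisons succeed. ∎

## 5 Discussion

### 5.1 Relating term automata and multitape automata

A weighted multitape automaton can be seen as a term automaton with one register and one unary alphabet per tape. Theorem 17 therefore extends Harju and Karhumäki's theorem on multiplicity equivalence [9].

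Their proof embeds the algebra of a product of free monoids in a division ring. Worrell gave a proof using generic matrices and the Amitsur–Levitzki theorem [16], which is the closest precedent for our use of matrices. Both arguments rely on a fixed collection of tapes. Here the number of threads grows with the diagram, and the dimension of each active thread contributes to $\Delta$. This is why we need dimensions below every fixed positive power of $n$.

### 5.2 Related work on schemes and identity testing

Sabelfeld [15] decides equivalence for *through* schemes. Danicic et al. [6] give a polynomial-time algorithm for structured, free and liberal schemes in which no function or predicate symbol occurs twice. Theorem 1 allows arbitrary flowcharts and repeated symbols.

Comparing read-once decision processes through multilinear polynomials goes back to Blum, Chandra and Wegman [4]. Lemma 9 applies that idea to infinitely many atoms. Our models are state sums of the kind used for graph homomorphism functions [8].

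Cut ranks are Nisan's measure for noncommutative branching programs [12]. Bogdanov and Wee [5] test noncommutative identities in dimension linear in the degree, and Arvind et al. [2] in dimension logarithmic in the number of monomials. Bhardwaj et al. [3] give explicit hitting points of polynomial dimension for branching programs. These bounds are too large for Theorem 16.

The halving argument of Lemma 14 resembles the constructions of Forbes and Shpilka [7] and the rank concentration of Agrawal, Saha and Saxena [1]. The algebra of Appendix B.2 is a Weyl algebra in characteristic two, whose matrix structure is classical [14].

### 5.3 Further work

**Free schemes.** We do not settle equivalence for free schemes that are not liberal. Such a scheme may compute a term twice, and Lemma 13 cannot force both occurrences to receive the same element of $\Omega$.

**Complexity.** Our procedure enumerates all tables and all small diagrams. We have not tried to optimise it, and the exact complexity of the problem remains to be determined.

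## A Proofs of Properties of Schemes

### A.1 Proof of the reduction to almost sure agreement

If $S_1$ and $S_2$ are equivalent, they agree under every $\mathcal T(J)$. So $S_1^{\mathcal T}$ and $S_2^{\mathcal T}$ agree everywhere.

Conversely, suppose their outcomes differ under $I$. If both halt, take the table with no entries. The disagreement depends on finitely many atoms, so it has positive probability. Otherwise we may assume that $S_2$ halts and $S_1$ diverges. Call function assignments and tests *proper steps*.

**An ultimately periodic path.** Let $O$ consist of the input constants and the terms computed by $S_2$ under $I$. It is finite and closed under subterms.

Since $S_1$ is liberal and free, only finitely many of its proper steps have all their arguments in $O$. After the last of them, every proper step has an argument outside $O$, and so every newly computed term is outside $O$. From then on, the set $Y$ of variables holding terms of $O$ is updated in a way that depends only on the instruction.

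Choose a subsequent nonempty segment of at most $2^ks$ steps that returns to the same location and the same $Y$. Follow the execution up to this cycle, and then repeat the cycle forever. Every proper step in the repetitions still has an argument outside $O$, so none tests an atom tested by $S_2$. By freeness, we can modify $I$ so that $S_1$ follows this path and the execution of $S_2$ is unchanged.

**The terms on the path.** One traversal of the cycle induces a partial map $\gamma$ on variables, where $\gamma(x)=y$ if the final value of $x$ is inherited from the initial value of $y$. Replace the cycle by its $k!$-fold repetition, so that $\gamma$ is idempotent.

Call the values of the fixed points of $\gamma$ at the start of the cycle *persistent*. There are at most $k$ of them. After each traversal, a variable holds either a fixed persistent term or a term computed in that traversal.

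Let $t_{\nu,i}$ be the term computed by the $i$-th function assignment in traversal $\nu\ge0$, where $i\le k!\,2^ks$. These terms are distinct, are not persistent, and lie outside $O$.

For $\nu\ge1$, each argument of a proper step in traversal $\nu$ is either a persistent term or $t_{\nu-\delta,a}$ with $\delta\in\{0,1\}$. The persistent term, or the pair $(\delta,a)$, does not depend on $\nu$. Each proper step has a nonpersistent argument, since it would otherwise repeat a term or an atom.

**The table.** Assign *intended labels* as follows:

- each persistent term has its own nonzero label;
- $t_{\nu,i}$ has label $(\nu\bmod3,\ i)$ for $\nu\ge1$;
- every other term has label $0$.

This uses at most $B$ nonzero labels. For each proper step in a traversal $\nu\ge2$, make a table entry at the intended labels of its arguments. Its value is the intended label of the result, or the truth value required by the path.

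We check that entries do not conflict. Take two such steps, in traversals $\nu$ and $\nu'$, with the same symbol and the same argument labels. At a nonpersistent position their arguments are $t_{\nu-\delta,a}$ and $t_{\nu'-\delta',a}$, with

$$\delta-\delta'\equiv\nu-\nu'\pmod 3.$$

Since $\delta-\delta'\in\{-1,0,1\}$, it has the same value $e$ at all these positions. For large $\kappa$, the first step in traversal $\kappa+e$ and the second in traversal $\kappa$ then have identical arguments. By liberality or freeness, they are the same step of the execution. So the two steps have the same position in the cycle, $e=0$, and $\nu\equiv\nu'\pmod3$. Their entries agree.

**An event of positive probability.** Let $O'$ consist of $O$ and all terms computed by $S_1$ up to the end of traversal $1$. Impose these finitely many conditions on $J$:

- For $t\in O'$, $\mathsf{seed}_\lambda(t)$ holds exactly when $\lambda$ is the intended label of $t$.
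- $J$ agrees with $I$ on the atoms tested by $S_2$, and on those tested by $S_1$ up to the end of traversal $1$.

Every entry has an argument label of the form $(\nu\bmod3,i)$, and no argument label $0$. By induction along the executions, all labels and test results are then as intended:

- No entry applies to a step of $S_2$, or to a step of $S_1$ before traversal $1$.
- In traversal $1$, a proper step with an argument $t_{0,a}$ matches no entry. Any other proper step matches the entry made for it in traversal $4$.
- From traversal $2$ onwards, every proper step matches its own entry.

On this event $S_2^{\mathcal T}$ halts and $S_1^{\mathcal T}$ diverges. ∎

### A.2 Proof of the translation into automata

**Fourier coefficients.** For a tuple of terms $\tau$, let $h_\tau$ be the indicator of the event that $S$ returns $\tau$. Two schemes agree almost surely exactly when their indicators agree almost surely for each of the countably many $\tau$.

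Write $\chi_\alpha=\pm1$ for the truth value of an atom $\alpha$. The products $\prod_{\alpha\in U}\chi_\alpha$, over finite sets $U$ of atoms, form an orthonormal basis of $L^2$. So it suffices to compare the coefficients

$$\widehat h_\tau(U)=\mathbb E\Big[h_\tau\prod_{\alpha\in U}\chi_\alpha\Big]=\sum_\pi 2^{-\#\mathrm{tests}(\pi)}\prod_{\alpha\in U}\chi_\alpha(\pi).\tag{1}$$

The sum is over the halting paths that return $\tau$ and test every atom of $U$. The second equality uses freeness, and the sum converges absolutely.

Let $\Sigma$ consist of $o$, the input constants, the function and predicate symbols, and a halt symbol for each arity used. Regard nullary symbols other than $o$ as unary symbols applied to $o$. Let $G(U,\tau)$ be the subterm closure of $U\cup\{\mathsf{halt}(\tau)\}$. This diagram determines $U$ and $\tau$. We construct $A_S$ with coefficient (1) on $G(U,\tau)$, and zero on all other diagrams.

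**The automaton.** We first allow silent moves, which create nothing. Prefix $S$ with assignments loading the input constants, and delete the locations from which no halt is reachable.

The automaton follows a path of $S$ and tracks which variables hold equal terms, as in Lemma 5. It marks each computed term as *ignored* or *kept*. It remembers whether each kept term has been *used*, meaning that it is an argument of a node already created. Its registers hold $o$ and the kept terms currently in variables. The moves are as follows.

- A copy is silent.
- A function assignment is either ignored silently or kept. Keeping it requires all its arguments to be kept, and creates its term.
- A test chooses a branch. It is either ignored silently, with weight $1/2$, or kept. Keeping it requires all its arguments to be kept, creates its atom, and has weight $\pm1/2$ according to the branch.
- A halt requires all its arguments to be kept, creates the halt node, and ends the run.

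No move may discard a kept term that remains unused, and no unused kept term may remain after the halt. The state reached by a halt has final weight $1$, and the others have final weight $0$. The start state has initial weight $1$, and moves other than tests have weight $1$.

In a completed run, the kept terms are closed under arguments, and each is an argument of a later node. They are therefore exactly the terms occurring in the kept atoms and the output. Conversely, a path occurring in (1) computes each of those terms exactly once, so it gives exactly one run with diagram $G(U,\tau)$. The weight of that run is its summand in (1). Liberality and freeness ensure that no run creates a node twice.

**Removing silent moves.** Silent moves only discard or rearrange registers. Their weights are the probabilities of the fair random walk on the flowchart, with at most one silent move for each edge.

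A halt is reachable from every remaining location. Hence the total weight of the silent paths of length $j$ from any state decays geometrically in $j$. For given end states and a given register injection, the total weight of the silent paths is thus an entry of a convergent series $\sum_jE^j=(I-E)^{-1}$, for a finite rational matrix $E$. We compute these weights and absorb them into the following transitions. ∎

## B Proofs of Properties of Models

### B.1 Proof of the existence of shallow layouts

Let the parent of each node be its most recently created argument. All arguments of a child of $u$ must be in registers just after $u$ is created. Since children are distinct terms, $u$ has at most $C$ of them.

Give each leaf of this tree *height* $0$. Give any other node the maximum height of its children, plus one if that maximum is attained more than once. This is the Strahler number. Assign slot $0$ to the child whose height equals that of its parent, if there is one, and distinct nonzero slots to the other children. Every level is then at most the height of $o$.

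Call a node *waiting* if it has been created but one of its children has not. A waiting node must be in a register. We show, by induction on the tree, that a subtree whose root $v$ has height $r$ contains at least $r$ waiting nodes at some time. It follows that all heights are at most $k$.

The claim is clear for $r\le1$, and it is inherited from a child of height $r$. Otherwise $v$ has two children of height $r-1\ge1$. Their subtrees contain $r-1$ waiting nodes at times $t\le t'$ respectively. At time $t$, the node $v$ exists and some node of the second subtree does not. The path between them contains a waiting node outside the first subtree. ∎

### B.2 Proof of the small matrices lemma

It suffices to treat characteristic two. Over a rational function field, first specialise the variables to rationals while keeping $g$ defined and nonzero. Scale the coefficients to coprime integers and reduce them modulo two. Cut ranks do not increase. If the result is nonzero in dimension $N$, so is the original polynomial.

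So let the coefficients lie in a field $\mathbb F$ of characteristic two.

**An algebra with scalar leading terms.** For indeterminates $a,b,e$, put

$$x=\begin{pmatrix}a&e\\0&a\end{pmatrix},\qquad y=\begin{pmatrix}b&0\\e&b\end{pmatrix}.$$

Then $x^2=a^2I$, $y^2=b^2I$ and $xy+yx=e^2I$. Moreover, $I,x,y,xy$ form a basis of the $2\times2$ matrices over $\mathbb F(a,b,e)$.

For $N=2^r$, take such a pair $x_i,y_i$ on each of $r$ tensor factors, with separate variables $a_i,b_i$ and a common $e$. The $N^2$ products

$$E_S=\prod_ix_i^{\alpha_i}y_i^{\beta_i},\qquad S=(\alpha,\beta)\in\{0,1\}^{2r},$$

form a basis of the $N\times N$ matrices over $\mathbb F(a_i,b_i,e)$.

Add indeterminates $\zeta_{c,S}$ for each letter $c$ of $g$, and put

$$P=\mathbb F[a_i,b_i,e,\zeta],\qquad D=\bigoplus_S\mathbb F[a_i^2,b_i^2,e^2,\zeta]\,E_S,\qquad X_c=\sum_S\zeta_{c,S}E_S.$$

The relations above show that $D$ is an algebra. It is graded by degree in $\zeta$. The matrices $X_c\in D$ differ from matrices of independent indeterminates by an invertible linear change of variables.

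An $\mathbb F$-basis of $D$ consists of the elements $zE_S$, where $z$ is a monomial in $a_i^2,b_i^2,e^2,\zeta$. The monomials $\mu=za^\alpha b^\beta\in P$ attached to these elements are all distinct. Writing $\hat\mu=zE_S$, we have

$$\hat\mu=\mu I+\text{terms of higher degree in }e.\tag{2}$$

**The induction.** For $t=0$ the degree is at most one, and dimension $1$ suffices. For $t\ge1$, let $L$ be the degree of $g$, and put

$$\ell=2^{2^{t-1}},\qquad h=\lfloor L/\ell\rfloor<\ell,\qquad N=N(t-1,4\rho),\qquad M=2\rho^2.$$

The number $N$ is a power of two, and

$$MN=2^{2t^2-1}\rho^{2t}\le N(t,\rho).$$

We show that $g$ is nonzero in dimension $MN$. If $h=0$ this follows directly from the induction hypothesis, so assume $h\ge1$.

*Step 1: evaluate the segments.* For a tuple of letters $c=(c_1,\dots,c_h)$, define

$$F_c=\sum_{u_0,\dots,u_h}g(u_0c_1u_1\cdots c_hu_h)\ u_0(X)\otimes\dots\otimes u_h(X).$$

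The sum is over words of total length $L-h$, and tensor products are over $\mathbb F$. Regard the family $F=(F_c)$ as one tensor, whose factors alternate between $D$ and letters. A cut of $F$ can correspond to any of $L+1$ cuts of $g$. Its cut ranks are therefore at most $(L+1)2^\rho\le2^{2\rho}$.

We claim that $F\ne0$. The grading by $\zeta$ separates the possible lengths of the $u_j$. So it suffices to consider the component in which $c_j$ has position $j\ell$, where all $u_j$ are shorter than $\ell$.

This component is obtained from $g$ by evaluating its segments at $X$, one after another. Suppose the tensor is nonzero before segment $j$ is evaluated. Apply linear functionals separately to all other factors, so as to leave a nonzero polynomial in segment $j$. This polynomial has cut ranks at most $2^\rho$. By the induction hypothesis it does not vanish at $X$. Thus each evaluation leaves the tensor nonzero, which proves the claim.

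*Step 2: take leading terms.* Expand $F$ in the basis $\hat\mu_0\otimes\dots\otimes\hat\mu_h$. Let $\nu$ be the least value of $\sum_j\deg_e\mu_j$ that occurs, over all $c$. Keep only the terms attaining $\nu$, and replace each $\hat\mu_j$ by $\mu_j$. This gives a nonzero family $F^0_c\in P^{\otimes(h+1)}$.

Its cut ranks are still at most $2^{2\rho}$. To see this, scale each basis element by $\eta^{\deg_e\mu}$, divide the tensor by $\eta^\nu$, and set $\eta=0$. None of these operations increases rank.

*Step 3: use few copies of $P$.* For each colour, take a fresh copy of all variables of $P$. Given colours $\chi=(\chi_0,\dots,\chi_h)$, write the $j$-th factor of $F_c^0$ in copy $\chi_j$ and multiply the factors. Call the resulting commutative polynomial $\kappa(c,\chi)$.

Fix $c$ with $F_c^0\ne0$. Then $\kappa(c,\chi)\neq0$ when the colours are distinct. The support of $\kappa(c,\cdot)$ is invariant under renaming colours, and its cut ranks are at most $2^{2\rho}$. Lemma 14 gives a word in the support with at most

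$$1+2^{t-1}\cdot2\rho\le M$$

colours, which we may take from $[M]$.

Consequently the polynomial

$$g'=\sum_{c}\ \sum_{\chi\in[M]^{h+1}}\kappa(c,\chi)\ Z_{\chi_0,c_1,\chi_1}Z_{\chi_1,c_2,\chi_2}\cdots Z_{\chi_{h-1},c_h,\chi_h}$$

in new noncommuting letters is nonzero. It has degree $h<\ell$, and its coefficients lie in a field of characteristic two. Fixing the colour shared by the two sides of a cut shows that its cut ranks are at most $M2^{2\rho}\le2^{4\rho}$. By the induction hypothesis, $g'(Z)\ne0$ when the $Z_{i,c,j}$ are $N\times N$ matrices of fresh indeterminates.

*Step 4: assemble the matrices.* For each letter $c$, let $Y_c$ be the $M\times M$ block matrix whose $(i,j)$ block is

$$\delta_{ij}X_c^{(i)}+\eta\,Z_{i,c,j}.$$

Here the superscript denotes copy $i$, and $\eta$ is a new variable.

Take the coefficient of $\eta^h$ in $g(Y)$ and add up all its blocks. The result is the sum, over $c$ and $\chi$, of the images of $F_c$ under

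$$d_0\otimes\dots\otimes d_h\ \longmapsto\ d_0^{(\chi_0)}\,Z_{\chi_0,c_1,\chi_1}\,d_1^{(\chi_1)}\cdots Z_{\chi_{h-1},c_h,\chi_h}\,d_h^{(\chi_h)}.$$

By (2), its part of total degree $\nu$ in the copies of $e$ is exactly $g'(Z)$, which is nonzero. Hence $g(Y)\ne0$. ∎

### B.3 Proof of the small models theorem

**Parameters.** Put $H(z)=(k+1)(Cz)^{k+1}$. Given $n$, define

$$w=n\,\Delta\big((n+1)H(n)\big),\qquad m=1+\lceil\log n\rceil\lceil\log w\rceil.$$

Let $t$ be least with $n<2^{2^t}$, let $\rho$ be the least power of two with $\rho\ge\max(2^t,\log w)$, and put $N=N(t,\rho)$. Then

$$\log w=O(\log n),\qquad m=O(\log^2n),\qquad\log N=O\big((\log\log n)^2\big),$$

with constants computable from $d$, $k$ and $C$. We can therefore compute $n_0$ such that every $n\ge n_0$ satisfies

$$m\le n,\qquad N\le n,\qquad\Delta\big(N\,H(m)\big)<n.\tag{3}$$

Fix such an $n$, and suppose that $[\![A]\!](G_0)\ne0$ with $|G_0|=n$.

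**A family of models.** Consider a layout with levels at most $k$, and colour its nodes with elements of $[n]$. We give names to threads and nodes:

- The thread of $o$ has the empty name.
- A node of colour $c$ in a thread named $\theta$ has name $(\theta,c)$.
- A thread attached to that node in slot $s\ge1$ has name $(\theta,c,s)$.

At most $H(z)$ node names use only colours from $[z]$.

For each possible thread name $\theta$, choose a *controller*. This is a row vector $\alpha_\theta$ together with square matrices $X_{\theta,c}$ for $c\in[n]$, of dimension at most $n+1$. It gives a nonempty colour word the weight

$$\lambda_\theta(c_1\cdots c_L)=\alpha_\theta X_{\theta,c_1}\cdots X_{\theta,c_L}\mathbf 1,$$

where $\mathbf 1$ is the all-ones column.

Take also independent indeterminates $z[\cdots]$. Define $\mathrm{val}(G)$ as the sum, over layouts with levels at most $k$ and over colourings, of

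$$\prod_{\text{threads }\tau}\lambda_{\mathrm{name}(\tau)}(\text{colour word of }\tau)\prod_{\substack{v=\sigma(u_1,\dots,u_r)\\v\ne o}}z\big[\sigma,\mathrm{name}(v),\mathrm{name}(u_1),\dots,\mathrm{name}(u_r)\big].$$

This is the value of a model in the sense of Definition 12. An element of $\Omega$ is a node name together with a matrix index. The weight $W$ is zero unless the name of the node is consistent with its slot and the name of its parent. Otherwise it is the corresponding $z$ times one further factor:

- in slot $0$, the entry of $X_{\theta,c}$ from the index of the parent to that of the node;
- in any other slot, the entry of $\alpha_\theta X_{\theta,c}$ at the index of the node.

The weight $W_o$ is defined like the second factor, with $\theta$ empty. Summing over indices gives the displayed product. Thus $|\Omega|\le(n+1)H(n)$.

We use two kinds of controller.

- The *positional* controller gives weight $1$ to the words $12\cdots L$ with $L\le n$, and weight $0$ to all others. It has dimension $n+1$.
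- The *generic* controller has dimension $N$. The entries of $\alpha_\theta$, and of $X_{\theta,c}$ for $c\le m$, are fresh indeterminates belonging to $\theta$. For $c>m$ we put $X_{\theta,c}=0$.

**Positional controllers detect $G_0$.** Suppose all controllers are positional. In a nonzero summand, the name of a node describes its path from $o$. Siblings have distinct slots, so distinct nodes have distinct names. The monomial in the $z$'s therefore determines the diagram.

By Lemma 11, $\mathrm{val}(G_0)$ is a nonempty sum of monomials, each with coefficient one. None of them occurs for another diagram. Hence $\Phi_n\ne0$.

**Replacing one controller.** We make the controllers generic one at a time, in decreasing order of level, and show that $\Phi_n$ remains nonzero.

When we reach $\theta$, all controllers at smaller levels are positional and all those at greater levels are generic. The first fact implies that a nonzero summand has at most one thread named $\theta$. Thus, for any choice of its controller,

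$$\Phi_n=g_0+\sum_{L=1}^n\ \sum_{u\in[n]^L}g_L(u)\,\lambda_\theta(u),\tag{4}$$

where $g_0$ and the $g_L$ do not depend on that choice.

The value of (4) is nonzero for the positional controller. So either $g_0\ne0$, or $g_L(12\cdots L)\ne0$ for some $L$. For the generic controller, the terms with different $L$ have different degrees in the entries of its matrices. This settles the case $g_0\neq 0$. In the other case it suffices to show that the $L$-th term stays nonzero. We use two properties of $g_L$.

*Its support is invariant under permutations of colours.* Let a permutation $\pi$ act on every name extending $\theta$, by changing the colour that immediately follows $\theta$. This permutes the $z$'s and the indeterminates of the deeper controllers, which are all generic. The resulting automorphism of the coefficient field sends $g_L(u)$ to $g_L(\pi u)$.

*Its cut ranks are at most $w$.* Give $\theta$ the one-dimensional controller with $\lambda_\theta\equiv1$, and take the multigraph of Lemma 13. Say that an edge, or the initial choice for $o$, *emits* $c$ if it creates a node named $(\theta,c)$. The nodes of a thread are created in order. Hence $g_L(u)$ is the total weight of the paths with $n-1$ edges that emit $u$.

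Split each such path just after its $i$-th emission. For a fixed time and vertex of the split, the total weight is a function of the first $i$ colours times a function of the remaining ones. There are at most $n\,\Delta((n+1)H(n))=w$ choices of time and vertex, which gives the bound.

By Lemma 14 and invariance under permutations, the restriction $g$ of $g_L$ to $[m]^L$ is nonzero. Its cut ranks are at most $w\le2^\rho$, and its degree is less than $2^{2^t}$. Lemma 15 gives $g(X_\theta)\ne0$ for the generic controller.

It follows that $\alpha_\theta\,g(X_\theta)\mathbf 1\ne0$. Otherwise $g(X_\theta)\mathbf 1$ would vanish identically. Conjugating the matrices would then give $g(X_\theta)Q\mathbf 1=0$ for every invertible $Q$, and so $g(X_\theta)=0$. Thus the $L$-th term of (4) is nonzero, as required.

**The final model.** When all controllers are generic, we still have $\Phi_n\ne0$. Only names with colours in $[m]$ and indices in $[N]$ now contribute. Restricting $\Omega$ to these gives $|\Omega|\le N\,H(m)$, and (3) gives $\Delta(|\Omega|)<n$. ∎
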